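\documentclass{amsart}
\usepackage[tmargin=1in,lmargin=1.35in,rmargin=1.35in]{geometry}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{btheorem}{Berndtsson's theorem}
\newtheorem*{question}{Question}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\CC}{\mathbf{C}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\tr}{tr}

\title[The sharp Aubin inequality on projective space]{The sharp Moser--Trudinger--Aubin inequality on complex projective space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{32Q20 (Primary) 32W20, 32A25, 35A23 (Secondary)}
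\keywords{Moser--Trudinger inequality, K-energy, reduced stability threshold, torus action, Bergman kernel}

\begin{document}

\begin{abstract}
We determine the best exponent in the Moser--Trudinger inequality on $\PP^n$ for potentials with vanishing moments, and we prove the inequality at that exponent. This gives the optimal coercivity constant of the K-energy modulo automorphisms. In particular, the analytic reduced stability threshold of $\PP^n$ equals $n/(n-\frac12-\frac13-\dots-\frac1{n+1})$.
\end{abstract}
\maketitle

\section{Introduction}

The Moser--Trudinger inequality on the two-sphere improves by a factor of two when the center of mass is fixed at the origin. We study the corresponding question for the complex Monge--Amp\`ere energy on $\PP^n$.

Let $\omega=\frac{i}{2\pi}\partial\bar\partial\log\|v\|^2$ be the Fubini--Study form, so that $dV=\omega^n$ is a probability measure. Let $\cH$ be the space of smooth real functions $\varphi$ with $\omega_\varphi=\omega+\frac{i}{2\pi}\partial\bar\partial\varphi>0$, and put
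\[
E(\varphi)=\frac1{n+1}\sum_{j=0}^n\int\varphi\;\omega_\varphi^j\wedge\omega^{n-j}.
\]
The Moser--Trudinger inequality with exponent $\gamma>0$ reads
\begin{equation}\label{eq:MT}
\log\int e^{-\gamma\varphi}\,dV\le-\gamma E(\varphi)+C .
\end{equation}
It holds on all of $\cH$ for $\gamma=n+1$, by Moser \cite{Mo} for $n=1$ and by Ding and Tian \cite{DT} in general. The automorphisms of $\PP^n$ rule out any larger exponent. To remove their effect, we attach to a probability measure $\mu$ the Hermitian matrix
\[
M(\mu)=(n+1)\int\frac{vv^*}{\|v\|^2}\,d\mu([v]),
\]
and call $\mu$ \emph{centered} if $M(\mu)$ is the identity. Equivalently, the moment map of $\mathrm{SU}(n+1)$ has mean zero with respect to $\mu$. We write $\mu_{\gamma,\varphi}$ for the probability measure proportional to $e^{-\gamma\varphi}dV$. The problem is to find the exponents for which \eqref{eq:MT} holds whenever $\mu_{\gamma,\varphi}$ is centered.

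For $n=1$ the answer is known. Aubin \cite{Au} obtained every $\gamma<4$. Gui and Moradifam \cite{GM} reached $\gamma=4$, even with $C=0$, as Chang and Yang \cite{CY} had conjectured.

In higher dimensions the problem is closely related to the coercivity of the K-energy modulo automorphisms. Darvas and Rubinstein \cite{DR} proved this coercivity on all K\"ahler--Einstein Fano manifolds, with a constant which is not explicit. Andreasson, Berman and Svensson \cite{ABS} encode the optimal constant in an \emph{analytic reduced stability threshold}. They conjecture that it is a limit of log canonical thresholds, and they treat the case of log Fano curves. On $\PP^n$, Berman's determinant inequality \cite{Be1}, applied to $\mathcal O(n+2)$, gives the exponent $n+2$ with $C=0$. To our knowledge, the best exponent and the threshold were not known for any $n\ge2$.

Our first result solves the problem in all dimensions. Put
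\[
h=1+\frac12+\dots+\frac1{n+1},\qquad
\gamma_n=\frac{n(n+1)}{n+1-h},\qquad
\sigma=\gamma_n-(n+1).
\]
Since $1<h\le1+n/2$, we have $0<\sigma\le n+1$. The gain $\sigma$ over the unconstrained exponent is asymptotic to $\log n$.

\begin{theorem}\label{thm:aubin}
Let $\gamma>0$. There is a constant $C$ such that \eqref{eq:MT} holds for all $\varphi\in\cH$ with $\mu_{\gamma,\varphi}$ centered if and only if $\gamma\le\gamma_n$. Moreover, there is a constant $C=C(n)$ such that every $\varphi\in\cH$ satisfies
\begin{equation}\label{eq:det}
\log\int e^{-\gamma_n\varphi}\,dV+\log\det M(\mu_{\gamma_n,\varphi})\le-\gamma_nE(\varphi)+C .
\end{equation}
\end{theorem}

For the application to the K-energy, recall the entropy and the energy of a probability measure,
\[
\Ent(\mu)=\int\log\frac{d\mu}{dV}\,d\mu,\qquad
E^*(\mu)=\sup_{\varphi\in\cH}\Bigl(E(\varphi)-\int\varphi\,d\mu\Bigr)\ge0 .
\]
The entropy is $+\infty$ if $\mu$ has no density. The functional $E$ is concave with derivative $\omega_\varphi^n$, so $E^*(\omega_\varphi^n)=E(\varphi)-\int\varphi\,\omega_\varphi^n$. This is Aubin's functional $(I-J)(\varphi)$. Mabuchi's K-energy is
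\begin{equation}\label{eq:mabuchi}
\nu(\varphi)=\Ent(\omega_\varphi^n)-(n+1)E^*(\omega_\varphi^n),
\end{equation}
see e.g.\ \cite{Be2}. For $g\in\SL_{n+1}(\CC)$, the function $\varphi^g=\varphi\circ g+\log(\|gv\|^2/\|v\|^2)$ is a potential of $g^*\omega_\varphi$.

\begin{theorem}\label{thm:entropy}
There is a constant $C=C(n)$ such that
\begin{enumerate}
\item every centered probability measure satisfies $\Ent(\mu)\ge\gamma_nE^*(\mu)-C$;
\item every $\varphi\in\cH$ satisfies $\nu(\varphi)\ge\sigma\cdot\inf_g\,(I-J)(\varphi^g)-C$.
\end{enumerate}
Neither $\gamma_n$ nor $\sigma$ can be replaced by a larger number, for any $C$.
\end{theorem}

In the anticanonical normalization, the reduced threshold of $\PP^n$ is therefore
\[
1+\frac{\sigma}{n+1}=\frac{n}{n+1-h}.
\]
For $n=1,2,3$ this is $2$, $12/7$ and $36/23$.

The main tool is an estimate for Bergman kernels at $n+1$ points. For a linear form $\ell$ of norm one, let $|\ell|$ denote the function $|\ell(v)|/\|v\|$ on $\PP^n$. Given $\varphi\in\cH$, let $\cA_\ell$ be the space of holomorphic functions $G$ on $\{\ell\ne0\}\subset\PP^n$ with
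\[
\|G\|^2=\int|G|^2\,|\ell|^{2\sigma}e^{-\gamma_n\varphi}\,dV<\infty .
\]
For $\ell(p)\ne0$ we set
\[
B_\ell(p)=|\ell|^{2\sigma}(p)\cdot\sup\{|G(p)|^2 : G\in\cA_\ell,\ \|G\|\le1\}.
\]
Points of $\PP^n$ will be represented by unit vectors. For a basis $p=(p_0,\dots,p_n)$ of unit vectors, $\ell_i$ denotes a linear form of norm one which vanishes at all $p_j$ with $j\ne i$.

\begin{theorem}\label{thm:bergman}
There is a constant $C=C(n)$ such that, for every $\varphi\in\cH$ and every basis $p$ of unit vectors,
\[
\frac1{n+1}\sum_{i=0}^n\log B_{\ell_i}(p_i)\ge\gamma_nE(\varphi)+\frac{\sigma}{n+1}\log|\det p|^2-C .
\]
\end{theorem}

The points $p_i$ are the fixed points of a maximal torus. Degenerating along a one-parameter subgroup reduces Theorem~\ref{thm:bergman} to torus invariant weights, at all these points simultaneously. We then cut the moment simplex into $n+1$ cells, which are permuted by the Weyl group, and estimate each kernel with the monomials of one cell. The number $\gamma_n$ is read off from the barycenters of the cells. The other two theorems follow by choosing the points at random.

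For log canonical thresholds, a reduction to torus invariant divisors by one-parameter subgroups is used in \cite[Section~5]{CS} and \cite[Section~2]{Su}. We replace the semicontinuity of thresholds used there by Berndtsson's subharmonicity theorem \cite{Bn}. The idea of estimating a Bergman kernel by deforming its weight is taken from Berndtsson and Lempert \cite{BL}.

Our proof does not determine the best additive constant, so the following analogue of the Chang--Yang conjecture is left open.

\begin{question}
For $n\ge2$, does \eqref{eq:MT} hold with $\gamma=\gamma_n$ and $C=0$ whenever $\mu_{\gamma_n,\varphi}$ is centered?
\end{question}

Unless stated otherwise, $C$ denotes a constant which depends only on $n$ and may change from line to line.

\section{Energy and determinants}\label{sec:energy}

We first recall how the energy is recovered from polynomials. For $\varphi\in\cH$ put
\[
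\Phi(v)=\varphi([v])+\log\|v\|^2 .
\]
The homogeneous polynomials of degree $k$ on $\CC^{n+1}$ form a space of dimension $N_k=\binom{n+k}{n}$. We give it the Hermitian norm $\|f\|_{k\varphi}^2=\int|f|^2e^{-k\Phi}dV$. For an orthonormal basis $(e_j)$ put $\rho_k=\sum_j|e_j|^2e^{-k\Phi}$. By the theorem of Bouche and Tian \cite{Bo,Ti},
\begin{equation}\label{eq:BT}
\rho_k/N_k\longrightarrow\omega_\varphi^n/dV\quad\text{uniformly as }k\to\infty .
\end{equation}
Let $D_k(\varphi)$ be the Gram determinant of the monomials $v^\alpha$, $|\alpha|=k$, and set
\[
\Lambda_k(\varphi)=-\frac1{kN_k}\log D_k(\varphi).
\]
The next lemma is well known; see \cite{BBo} for a much more general statement.

\begin{lemma}\label{lem:energy}
For every $\varphi\in\cH$ we have
\[
E(\varphi)\le\liminf_k\Lambda_k(\varphi)\le\limsup_k\Lambda_k(\varphi)\le E(\varphi)+\log(n+1).
\]
\end{lemma}
\begin{proof}
For $0\le s\le1$, the derivative of $\Lambda_k(s\varphi)$ is $N_k^{-1}\int\varphi\rho_k\,dV$, where $\rho_k$ is formed with $s\varphi$. It is bounded by $\sup|\varphi|$, and it tends to $\int\varphi\,\omega_{s\varphi}^n$ by \eqref{eq:BT}. Integrating over $s$ gives $\Lambda_k(\varphi)-\Lambda_k(0)\to E(\varphi)$.

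For $\varphi=0$ the monomials are orthogonal, and $v^\alpha$ has squared norm $\alpha!/(k!\,N_k)$. This number lies between $N_k^{-1}(n+1)^{-k}$ and $1$. Hence $0\le\Lambda_k(0)\le\log(n+1)+k^{-1}\log N_k$.
\end{proof}

We also need the behavior of our functionals under automorphisms. Put
\[
\kappa_\mu(g)=\int\log\frac{\|gv\|^2}{\|v\|^2}\,d\mu,\qquad g\in\SL_{n+1}(\CC).
\]
Part (3) of the following lemma goes back to Bourguignon, Li and Yau \cite{BLY}.

\begin{lemma}\label{lem:group}
Let $\mu$ be a probability measure with smooth positive density.
\begin{enumerate}
\item $E^*(g_*\mu)=E^*(\mu)+\kappa_\mu(g)$ and $\Ent(g_*\mu)=\Ent(\mu)+(n+1)\kappa_\mu(g)$.
\item If $\mu$ is centered, then $\kappa_\mu\ge0$.
\item There is a $g$ such that $g_*\mu$ is centered.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The derivative of $E(\varphi^g)-E(\varphi)$ with respect to $\varphi$ vanishes, since $\omega_{\varphi^g}=g^*\omega_\varphi$. This difference therefore defines a homomorphism $\SL_{n+1}(\CC)\to\RR$, which has to be zero. Together with $\int\varphi\,d(g_*\mu)=\int\varphi^gd\mu-\kappa_\mu(g)$, this gives the first formula. The second one follows from $g^*dV=(\|gv\|/\|v\|)^{-2(n+1)}dV$.

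(2) Write $g^*g=e^A$ with $A$ Hermitian and traceless. For a unit vector $v$, concavity of the logarithm gives $\log\langle e^Av,v\rangle\ge\langle Av,v\rangle$. The right side has integral $\tr A/(n+1)=0$.

(3) For each $g$ there is a linear form $\ell$ of norm one with $\|gv\|\ge\|g\|\,|\ell(v)|$ for all $v$, where $\|g\|$ is the operator norm. Since the density of $\mu$ is bounded, $\int\log|\ell|^2d\mu$ is bounded below uniformly in $\ell$. Hence $\kappa_\mu$ is proper and has a minimum at some $g$. Differentiating $\kappa_\mu(e^{sA}g)$ at $s=0$ gives $\tr(A\,M(g_*\mu))=0$ for all traceless Hermitian $A$. As $M(g_*\mu)$ has trace $n+1$, it is the identity.
\end{proof}

\section{Torus invariant weights and cells of the simplex}\label{sec:toric}

Let $\Delta=\{a\in\RR_{\ge0}^{n+1}:\sum_ja_j=1\}$. It is the union of the cells
\[
P_i=\{a\in\Delta: a_i\ge a_j\text{ for all }j\},\qquad i=0,\dots,n,
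\]
which have equal volume and overlap in sets of measure zero. We write $\av_P$ for the average over $P$ with respect to Lebesgue measure.

\begin{lemma}\label{lem:bary}
We have $\av_\Delta(\max_ja_j)=h/(n+1)$, and $\av_{P_i}(a_j)=1/\gamma_n$ for $j\ne i$.
\end{lemma}
\begin{proof}
Let $\xi_0,\dots,\xi_n$ be independent exponential random variables of mean one, with sum $S$. Then $\xi/S$ is uniformly distributed on $\Delta$ and independent of $S$. Hence
\[
(n+1)\av_\Delta(\max_ja_j)=\EE(\max_j\xi_j)=\int_0^\infty\bigl(1-(1-e^{-s})^{n+1}\bigr)ds=h .
\]
By symmetry $\av_{P_i}(a_i)=h/(n+1)$, and the other $n$ coordinates have equal averages over $P_i$. Their common value is $\frac1n\bigl(1-\frac h{n+1}\bigr)=1/\gamma_n$.
\end{proof}

The next estimate is a form of the lower bound for the toric Ding functional, compare \cite{BBe}. We include a direct proof.

\begin{lemma}\label{lem:convex}
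Let $P\subset\RR^n$ be a convex body with barycenter $b$, and let $\gamma>0$. There is a constant $C(P,\gamma)$ with the following property. If $u\colon\RR^n\to\RR$ and $q\colon P\to\RR$ are continuous and $u(y)\ge\langle a,y\rangle+q(a)$ for all $y\in\RR^n$ and $a\in P$, then
\[
\int_{\RR^n}e^{-\gamma(u(y)-\langle b,y\rangle)}dy\le C(P,\gamma)\,e^{-\gamma\av_P(q)}.
\]
\end{lemma}
\begin{proof}
After translating $P$ and subtracting $\langle b,y\rangle$ from $u$, we may assume $b=0$. The convex function $f(a)=\sup_y(\langle a,y\rangle-u(y))$ satisfies $-u(0)\le f\le-q$ on $P$. It therefore suffices to prove $\int e^{-\gamma u}\le C(P,\gamma)e^{\gamma m}$, where $m=\av_P(f)$.

Let $y_0$ be a subgradient of $f$ at the interior point $0$. Replacing $u(y)$ by $u(y+y_0)+f(0)$ replaces $f(a)$ by $f(a)-\langle a,y_0\rangle-f(0)$. Since $b=0$, this multiplies both sides of the desired inequality by $e^{-\gamma f(0)}$. So we may assume $f\ge0$ and $f(0)=0$.

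Choose $r>0$ such that $P$ contains the ball of radius $2r$ about $0$. For $|a|\le r$, the value $f(a)$ is at most the average of $f$ over the ball of radius $r$ about $a$. As $f\ge0$, this is at most $C_0m$, where $C_0$ depends only on $P$. From $u(y)\ge\langle a,y\rangle-f(a)$ we obtain
\[
u(y)\ge\max\{0,\ r|y|-C_0m\}.
\]
Hence $\int e^{-\gamma u}\le C_1(1+m)^n\le C_2e^{\gamma m}$, with $C_1$ and $C_2$ depending only on $P$ and $\gamma$.
\end{proof}

Let $x_0,\dots,x_n$ be linear coordinates on $\CC^{n+1}$. For a function $\psi$ on $\CC^{n+1}\setminus\{0\}$ we denote by $\psi^{(i)}$ its restriction to $\{x_i=1\}$. We identify this hyperplane with $\CC^n$ by the coordinates $z_j=x_j$, $j\ne i$, and write $d\lambda$ for Lebesgue measure in these coordinates.

\begin{proposition}\label{prop:toric}
Let $k\ge1$, let $q_\alpha$ be real numbers indexed by the exponents with $|\alpha|=k$, and put $\psi=\frac1k\log\sum_\alpha e^{kq_\alpha}|x^\alpha|^2$. Then
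\[
\frac1{n+1}\sum_{i=0}^n\log\int_{\CC^n}e^{-\gamma_n\psi^{(i)}}d\lambda\le-\frac{\gamma_n}{N_k}\sum_\alpha q_\alpha+C .
\]
\end{proposition}
\begin{proof}
Consider the Bernstein polynomial $q(a)=\sum_\alpha\frac{k!}{\alpha!}a^\alpha q_\alpha$ on $\Delta$. Each function $\frac{k!}{\alpha!}a^\alpha$ has average $1/N_k$, so $\av_\Delta(q)=N_k^{-1}\sum_\alpha q_\alpha$.

Fix $i$ and put $y_j=\log|z_j|^2$ for $j\ne i$. Then $\psi^{(i)}$ is a function $u(y)$, and $u(y)\ge q_\alpha+\frac1k\sum_{j\ne i}\alpha_jy_j$ for every $\alpha$. For $a\in\Delta$, the numbers $\frac{k!}{\alpha!}a^\alpha$ form a probability distribution under which $\alpha/k$ has mean $a$. Averaging gives
\[
u(y)\ge q(a)+\sum_{j\ne i}a_jy_j .
\]
We regard $P_i$ as a convex body in $\RR^n$ by omitting the coordinate $a_i$. By Lemma~\ref{lem:bary} its barycenter $b$ satisfies $\gamma_n\langle b,y\rangle=\sum_{j\ne i}y_j$. So Lemma~\ref{lem:convex} yields
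\[
\int_{\CC^n}e^{-\gamma_n\psi^{(i)}}d\lambda
=\pi^n\int_{\RR^n}e^{-\gamma_nu(y)+\sum_{j\ne i}y_j}\,dy
\le C\,e^{-\gamma_n\av_{P_i}(q)}.
\]
It remains to take logarithms and to use $\frac1{n+1}\sum_i\av_{P_i}(q)=\av_\Delta(q)$.
\end{proof}

\section{Torus degenerations and Bergman kernels}\label{sec:degeneration}

For a continuous function $\chi$ on $\CC^n$ let
\[
K(\chi)=\sup\Bigl\{|G(0)|^2: G\text{ entire},\ \int_{\CC^n}|G|^2e^{-\chi}d\lambda\le1\Bigr\}.
\]
This quantity increases with $\chi$, and $K(\chi+c)=e^cK(\chi)$ for constants $c$. Testing with a constant function gives $K(\chi)\ge(\int e^{-\chi}d\lambda)^{-1}$. We use the following case of \cite[Theorem~1.1]{Bn}.

\begin{btheorem}
Let $\chi$ be a smooth plurisubharmonic function on $\CC\times\CC^n$. Then $t\mapsto\log K(\chi(t,\cdot))$ is subharmonic on $\CC$ or identically $-\infty$.
\end{btheorem}

In the next proof we work with triangular orthogonal bases, as in the theory of Chebyshev constants \cite{Za,WN}.

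\begin{proposition}\label{prop:degeneration}
Let $\varphi\in\cH$, let $p=(p_0,\dots,p_n)$ be a basis of $\CC^{n+1}$, and let $x_0,\dots,x_n$ be the dual coordinates. Then
\[
\frac1{n+1}\sum_{i=0}^n\log K(\gamma_n\Phi^{(i)})\ge\gamma_nE(\varphi)+\frac{\gamma_n}{n+1}\log|\det p|^2-C .
\]
\end{proposition}
\begin{proof}
Fix $k$, and choose $w\in\ZZ^{n+1}$ such that the numbers $w\cdot\alpha$, $|\alpha|=k$, are distinct. The Gram--Schmidt process gives a basis
\[
f_\alpha=x^\alpha+\sum_{w\cdot\beta>w\cdot\alpha}c_{\alpha\beta}\,x^\beta
\]
which is orthogonal for $\|\cdot\|_{k\varphi}$. Define $q_\alpha$ by $\|f_\alpha\|_{k\varphi}^2=e^{-kq_\alpha}$. The product of these squared norms is the Gram determinant of the monomials $x^\alpha$. The matrix expressing the $x^\alpha$ in terms of the $v^\beta$ has determinant $(\det p)^{-kN_k/(n+1)}$. Hence
\begin{equation}\label{eq:mean}
\frac1{N_k}\sum_\alpha q_\alpha=\Lambda_k(\varphi)+\frac1{n+1}\log|\det p|^2 .
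\end{equation}

Now we apply the one-parameter subgroup $t^wx=(t^{w_0}x_0,\dots,t^{w_n}x_n)$. The expression
\[
f_{\alpha,t}(x)=t^{-w\cdot\alpha}f_\alpha(t^wx)=x^\alpha+\sum_{w\cdot\beta>w\cdot\alpha}c_{\alpha\beta}\,t^{w\cdot(\beta-\alpha)}x^\beta
\]
is a polynomial in $(t,x)$. For every $t\in\CC$ the $f_{\alpha,t}$ form a basis of the polynomials of degree $k$, so they have no common zero with $x\ne0$. Therefore
\[
\psi_t(x)=\frac1k\log\sum_\alpha e^{kq_\alpha}|f_{\alpha,t}(x)|^2
\]
is smooth and plurisubharmonic on $\CC\times(\CC^{n+1}\setminus\{0\})$.

Fix $i$. For $|s|=1$ we have $\psi_s(x)=\psi_1(s^wx)=\psi_1(s^{-w_i}s^wx)$. The map $x\mapsto s^{-w_i}s^wx$ preserves $\{x_i=1\}$ and rotates the coordinates $z_j$. It fixes $z=0$ and preserves $d\lambda$. So $K(\gamma_n\psi_s^{(i)})$ is constant on the unit circle. By Berndtsson's theorem and the sub-mean value inequality,
\begin{equation}\label{eq:monotone}
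K(\gamma_n\psi_1^{(i)})\ge K(\gamma_n\psi_0^{(i)})\ge\Bigl(\int_{\CC^n}e^{-\gamma_n\psi_0^{(i)}}d\lambda\Bigr)^{-1}.
\end{equation}
We only used that $p_i$ is fixed by the subgroup. Thus \eqref{eq:monotone} holds for all $i$ with the same weight $\psi_0$.

The weight $\psi_0$ is of the form considered in Proposition~\ref{prop:toric}. At the other end we have $\psi_1=\Phi+\frac1k\log\rho_k\le\Phi+\varepsilon_k$, where $\varepsilon_k\to0$ by \eqref{eq:BT}. Hence $K(\gamma_n\Phi^{(i)})\ge e^{-\gamma_n\varepsilon_k}K(\gamma_n\psi_1^{(i)})$. Combining this with \eqref{eq:monotone}, Proposition~\ref{prop:toric} and \eqref{eq:mean}, we get
\[
\frac1{n+1}\sum_i\log K(\gamma_n\Phi^{(i)})\ge\gamma_n\Bigl(\Lambda_k(\varphi)+\frac{\log|\det p|^2}{n+1}-\varepsilon_k\Bigr)-C .
\]
The constant $C$ does not depend on $k$, $\varphi$ or $p$. We let $k\to\infty$ and apply Lemma~\ref{lem:energy}.
\end{proof}

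To pass from coordinates to the functions $B_\ell$, let $d\lambda_\ell$ be the Euclidean measure on the affine hyperplane $\{\ell=1\}\subset\CC^{n+1}$, where $\ell$ has norm one. On this chart $dV=\frac{n!}{\pi^n}\|v\|^{-2(n+1)}d\lambda_\ell$ and $|\ell|=\|v\|^{-1}$. Consequently
\begin{equation}\label{eq:chart}
|\ell|^{2\sigma}e^{-\gamma_n\varphi}\,dV=\frac{n!}{\pi^n}\,e^{-\gamma_n\Phi}\,d\lambda_\ell .
\end{equation}

\begin{lemma}\label{lem:mass}
The dimension $d$ of $\cA_\ell$ is finite and depends only on $n$. The function $B_\ell(p)$ is positive and continuous on $\{(\ell,p):\ell(p)\ne0\}$, and
\[
\int B_\ell\;e^{-\gamma_n\varphi}\,dV=d .
\]
\end{lemma}
\begin{proof}
Choose orthonormal affine coordinates $z$ on $\{\ell=1\}$ with $\|v\|^2=1+|z|^2$. Since $\varphi$ is bounded, \eqref{eq:chart} shows that $\cA_\ell$ consists of the entire functions which are square integrable for $(1+|z|^2)^{-\gamma_n}d\lambda_\ell$. These are the polynomials of degree less than $\gamma_n-n$, and they include the constants.

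For an orthonormal basis $G_1,\dots,G_d$ we have $B_\ell=|\ell|^{2\sigma}\sum_j|G_j|^2$. This gives positivity and the value of the integral. Locally in $\ell$, the coordinates and the orthonormal basis can be chosen continuously, which gives continuity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bergman}]
Fix $i$, and normalize $\ell_i$ so that $s=\ell_i(p_i)$ is positive. Put $\tau=\|\bigwedge_{j\ne i}p_j\|$, so that $|\det p|=s\tau$. The map
\[
z\longmapsto v=s^{-1}\Bigl(p_i+\sum_{j\ne i}z_jp_j\Bigr)
\]
parametrizes $\{\ell_i=1\}$. We have $d\lambda_{\ell_i}=s^{-2n}\tau^2d\lambda$ and $\Phi^{(i)}(z)=\Phi(v)+\log s^2$. By \eqref{eq:chart},
\[
e^{-\gamma_n\Phi^{(i)}}d\lambda
=s^{2n-2\gamma_n}\tau^{-2}e^{-\gamma_n\Phi}d\lambda_{\ell_i}
=\frac{\pi^n}{n!}\,s^{-2\sigma}|\det p|^{-2}\cdot|\ell_i|^{2\sigma}e^{-\gamma_n\varphi}dV .
\]
Multiplying a measure by a constant divides its Bergman kernel by that constant. Hence
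\[
K(\gamma_n\Phi^{(i)})=\frac{n!}{\pi^n}\,|\det p|^2\,B_{\ell_i}(p_i).
\]
The theorem now follows from Proposition~\ref{prop:degeneration}, because $\frac{\gamma_n}{n+1}-1=\frac\sigma{n+1}$.
\end{proof}

\section{Comparing entropy and energy}\label{sec:comparing}

In this section we prove the inequalities of Theorems~\ref{thm:aubin} and~\ref{thm:entropy}. Their optimality is shown in Section~\ref{sec:examples}. Expanding the determinant shows that every probability measure $\mu$ satisfies
\begin{equation}\label{eq:andreief}
c\int|\det p|^2\,d\mu(p_0)\cdots d\mu(p_n)=\det M(\mu),\qquad c=\frac{(n+1)^{n+1}}{(n+1)!}.
\end{equation}

\begin{proof}[Proof of the inequalities in Theorem~\ref{thm:entropy}]
Let $\mu=f\,dV$ be centered and of finite entropy, and let $\varphi\in\cH$. By \eqref{eq:andreief}, $c|\det p|^2\mu^{\otimes(n+1)}$ is a probability measure on $(\PP^n)^{n+1}$. It is symmetric in the points and is carried by the bases. We denote its expectation by $\EE$, and we use three of its properties.
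\begin{itemize}
\item[(a)] We have $\EE\log|\det p|^2\ge-\log c$. Indeed, $\EE\log(c|\det p|^2)$ is a relative entropy with respect to $\mu^{\otimes(n+1)}$, so it is non-negative.
\item[(b)] The point $p_0$ has law $\mu$. Indeed, $\int|\det p|^2d\mu(p_1)\cdots d\mu(p_n)$ depends on $\mu$ only through $M(\mu)$. We may thus replace $\mu$ by $dV$ in this integral, and unitary invariance shows that it is independent of $p_0$.
\item[(c)] Given $p_1,\dots,p_n$, the point $p_0$ has law $(n+1)|\ell_0|^2\mu\le(n+1)\mu$. Indeed, as a function of $p_0$ the density $|\det p|^2$ is proportional to $|\ell_0|^2$, and $\int|\ell_0|^2d\mu=1/(n+1)$.
\end{itemize}
The function $B_{\ell_0}$ depends only on $p_1,\dots,p_n$. So (c) and Lemma~\ref{lem:mass} give
\[
\EE\Bigl(\frac{B_{\ell_0}(p_0)\,e^{-\gamma_n\varphi(p_0)}}{f(p_0)}\Bigr)\le(n+1)d .
\]
The function $\log f$ is $\mu$-integrable, since the entropy is finite. Jensen's inequality and (b) therefore yield
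\[
\EE\log B_{\ell_0}(p_0)\le\gamma_n\int\varphi\,d\mu+\Ent(\mu)+\log\bigl((n+1)d\bigr).
\]
On the other hand, Theorem~\ref{thm:bergman}, the symmetry of the measure and (a) give
\[
\EE\log B_{\ell_0}(p_0)\ge\gamma_nE(\varphi)-C .
\]
Thus $\Ent(\mu)\ge\gamma_n(E(\varphi)-\int\varphi\,d\mu)-C$. Taking the supremum over $\varphi$ proves (1).

For (2), use Lemma~\ref{lem:group}(3) to choose $g$ such that $\mu=\omega_{\varphi^g}^n=(g^{-1})_*\omega_\varphi^n$ is centered. By \eqref{eq:mabuchi} and Lemma~\ref{lem:group}(1) we have $\nu(\varphi)=\nu(\varphi^g)$. Now (1) gives
\[
\nu(\varphi)=\Ent(\mu)-(n+1)E^*(\mu)\ge\sigma E^*(\mu)-C=\sigma\,(I-J)(\varphi^g)-C.\qedhere
\]
\end{proof}

\begin{proof}[Proof of the inequalities in Theorem~\ref{thm:aubin}]
Let $\gamma>0$, $\mu=\mu_{\gamma,\varphi}$ and $Z=\int e^{-\gamma\varphi}dV$. Then $\Ent(\mu)=-\gamma\int\varphi\,d\mu-\log Z$, and so
\begin{equation}\label{eq:duality}
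\log Z+\gamma E(\varphi)\le\gamma E^*(\mu)-\Ent(\mu).
\end{equation}
If $\mu$ is centered and $\gamma\le\gamma_n$, the right side is at most $C$, by Theorem~\ref{thm:entropy}(1) and $E^*\ge0$. This proves \eqref{eq:MT}.

For \eqref{eq:det}, take $\gamma=\gamma_n$ and let $\varphi\in\cH$ be arbitrary. We have $|\det p|\le1$ and $\sigma\le n+1$. Hence Theorem~\ref{thm:bergman} and the inequality of arithmetic and geometric means give
\[
e^{\gamma_nE(\varphi)-C}\,|\det p|^2\le\frac1{n+1}\sum_{i=0}^nB_{\ell_i}(p_i)
\]
for every basis $p$ of unit vectors. We integrate against $\mu^{\otimes(n+1)}$, for which almost every tuple is a basis. In the $i$-th summand we integrate first over $p_i$ and obtain $d/Z$ by Lemma~\ref{lem:mass}. With \eqref{eq:andreief} this becomes
\[
e^{\gamma_nE(\varphi)-C}\det M(\mu)\le cd/Z,
\]
which is \eqref{eq:det}.
\end{proof}

\section{Symmetric potentials and optimality}\label{sec:examples}

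\subsection{Concentration at the coordinate points}
Let $m=(n+1)!$. For $t\ge0$ consider
\[
\Phi_t(v)=\frac1m\log\sum_{|\alpha|=m}e^{-t\max_j\alpha_j}|v^\alpha|^2,\qquad\varphi_t=\Phi_t-\log\|v\|^2 .
\]
The form $m\,\omega_{\varphi_t}$ is the pullback of a Fubini--Study form under the Veronese embedding, so $\varphi_t\in\cH$. The function $\varphi_t$ is invariant under the group of unitary monomial matrices. This group acts irreducibly on $\CC^{n+1}$. By Schur's lemma, $\mu_{\gamma,\varphi_t}$ is centered for every $\gamma$.

\begin{proposition}\label{prop:example}
For every $\gamma>0$ there is a constant $C'=C'(n,\gamma)$ such that
\[
\log\int e^{-\gamma\varphi_t}dV+\gamma E(\varphi_t)\ge n\Bigl(\frac{\gamma}{\gamma_n}-1\Bigr)t-C'\qquad\text{for all }t\ge0.
\]
\end{proposition}
\begin{proof}
For $v$ with non-zero coordinates put
\[
\Psi_t(v)=\max_{a\in\Delta}\Bigl(\sum_ja_j\log|v_j|^2-t\max_ja_j\Bigr).
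\]
The function being maximized is affine on each simplex of the barycentric subdivision of $\Delta$. The vertices of this subdivision lie in $\frac1m\ZZ^{n+1}$. Hence
\[
\Psi_t\le\Phi_t\le\Psi_t+m^{-1}\log N_m .
\]

Suppose that $v_0=1$ and $|v_j|^2\le e^{-t}$ for $j\ge1$. Then the function being maximized is at most $-t(1-a_0)-ta_0=-t$. So $\varphi_t\le-t+C$ on this polydisc, whose $dV$-measure is at least $e^{-nt-C}$. It follows that
\[
\log\int e^{-\gamma\varphi_t}dV\ge(\gamma-n)t-(1+\gamma)C .
\]

For $|\alpha|=k$, the choice $a=\alpha/k$ gives $|v^\alpha|^2e^{-k\Phi_t}\le e^{t\max_j\alpha_j}$. By Hadamard's inequality for the Gram determinant,
\[
\Lambda_k(\varphi_t)\ge-\frac t{N_k}\sum_{|\alpha|=k}\max_j\frac{\alpha_j}k .
\]
The right side tends to $-th/(n+1)$ by Lemma~\ref{lem:bary}. So Lemma~\ref{lem:energy} gives
\[
E(\varphi_t)\ge-\frac{th}{n+1}-\log(n+1).
\]
We combine the two estimates and use $\gamma-n-\gamma h/(n+1)=n(\gamma/\gamma_n-1)$.
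\end{proof}

\subsection{Optimality of the constants}

\begin{proof}[End of the proofs of Theorems~\ref{thm:aubin} and~\ref{thm:entropy}]
Let $\gamma>\gamma_n$. The measures $\mu_t=\mu_{\gamma,\varphi_t}$ are centered. By Proposition~\ref{prop:example} there is no constant $C$ for which all $\varphi_t$ satisfy \eqref{eq:MT}. This completes the proof of Theorem~\ref{thm:aubin}.

By \eqref{eq:duality} we also have
\begin{equation}\label{eq:diverge}
\Ent(\mu_t)-\gamma E^*(\mu_t)\longrightarrow-\infty ,
\end{equation}
so $\gamma_n$ is optimal in Theorem~\ref{thm:entropy}(1).

Finally, $\mu_t$ has a smooth positive density. By Yau's theorem \cite{Ya} there is $\chi_t\in\cH$ with $\omega_{\chi_t}^n=\mu_t$. Parts (1) and (2) of Lemma~\ref{lem:group} show that $\inf_g(I-J)(\chi_t^g)=E^*(\mu_t)$. Hence
\[
\nu(\chi_t)-(\gamma-n-1)\inf_g\,(I-J)(\chi_t^g)
\]
equals the left side of \eqref{eq:diverge} and is not bounded below. So $\sigma$ is optimal in Theorem~\ref{thm:entropy}(2).
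\end{proof}

\begin{remark}
Let $\Gamma\subset\mathrm U(n+1)$ be any subgroup which acts irreducibly. By Schur's lemma and Theorem~\ref{thm:aubin}, inequality \eqref{eq:MT} holds with $\gamma=\gamma_n$ for all $\Gamma$-invariant $\varphi\in\cH$, with a constant independent of $\Gamma$. If $\Gamma$ normalizes the diagonal torus, then the potentials $\varphi_t$ are $\Gamma$-invariant. In that case $\gamma_n$ is also the best exponent for $\Gamma$-invariant potentials.
\end{remark}

\end{document}
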